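\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\lam{\lambda}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\one{\mathbf 1}
\newcommand\Ccal{\mathcal C}
\newcommand\Dcal{\mathcal D}
\newcommand\Lcal{\mathcal L}
\newcommand\Pcal{\mathcal P}

\begin{document}

\title[Stability of anti-de Sitter space]
{Nonlinear stability of anti-de Sitter space\\ for spherically symmetric radiation fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\subsection*{Abstract}{\small
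We consider the spherically symmetric Einstein--Euler equations with negative cosmological constant for a radiation fluid, with a reflecting boundary condition at conformal infinity. We prove that anti-de Sitter space is nonlinearly stable for this system. Measurable initial data that are small in a weighted sup norm generate a global entropy solution, which includes the center and may contain shock waves and vacuum. For every entropy solution with such data, the metric stays uniformly close to the anti-de Sitter metric, and no trapped sphere ever forms. This contrasts with the black hole formation proved by Moschidis for collisionless radiation in a scale-invariant norm, and observed numerically by Bizo\'n and Rostworowski for scalar fields. The proof rests on a maximum principle for the Riemann invariants, with weights built from the Hawking mass and the entropy of the fluid. It shows that the mass within a sphere of radius $r$ is $O(r^{4/\sqrt3-1})$ uniformly in time, however often the waves are reflected. The solutions are constructed by compensated compactness.
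}

\section{Introduction and main result}

\subsection{Purpose of this paper}

Anti-de Sitter (AdS) space is the maximally symmetric solution of the Einstein equations with negative cosmological constant. Its conformal infinity is timelike. When a reflecting condition is imposed there, a perturbation cannot disperse, and it is focused toward the center again and again. The question is whether these passages eventually concentrate enough mass to form a black hole. Our purpose is to answer it, in spherical symmetry, for a perfect fluid whose pressure $p$ and energy density $\mu$ obey the radiation law
$$
p=\mu/3 .
$$
This is the matter model of the thermal AdS phase of Hawking and Page (1983). Its static configurations were studied by Page and Phillips (1985).

Dafermos and Holzegel (2006) conjectured that AdS space is unstable under reflecting boundary conditions. Bizo\'n and Rostworowski (2011) gave numerical evidence that scalar fields of fixed profile and arbitrarily small amplitude collapse. Moschidis (2020, 2023) proved instability for null dust with an inner mirror and for massless Vlasov matter. More recently, Kehle and Moschidis (2026) established weakly turbulent behavior on Schwarzschild--AdS backgrounds. On the side of stability, the known theorems that hold for all time use a loss of energy, either through a horizon (Holzegel and Smulevici, 2013) or, for linear fields, through a dissipative boundary (Holzegel, Luk, Smulevici, and Warnick, 2020). We know of no earlier theorem of global nonlinear stability for four-dimensional AdS space itself with a reflecting boundary and dynamical matter.

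A fluid forms shocks, so the problem must be posed for weak solutions. Large solutions of the planar relativistic Euler equations with a linear pressure law were constructed by Smoller and Temple (1993) for data of bounded variation, and by LeFloch and Yamazaki (2007) for bounded data with vacuum. For the spherically symmetric Einstein--Euler system, Groah and Temple (2004) obtained solutions with shocks locally in time and away from the center, and Burtscher and LeFloch (2014) obtained solutions that form trapped surfaces. A global theory in torus symmetry, where there is no center, is due to Le~Floch and LeFloch (2026a, 2026b). At the center the density cannot be expected to stay bounded, even without gravity; see the computations of Kunik, Liu, and Warnecke (2020) and the smooth imploding solutions of Shao, Wei, and Zhang (2024).

We therefore have two things to show. An implosion at the center must be too weak to make gravity strong, and repeated reflections must not make the implosions stronger.

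\subsection{Einstein--Euler equations}

We normalize the cosmological constant to $-3$ and write the area radius as $r=\tan x$, with $0\le x<\pi/2$. Throughout, $s:=\sin x$ and $h:=\cos^3x/\sin x$. The metric has the form
\be\label{metric}
g=\frac1{\cos^2x}\Big(-Ae^{-2\delta}dt^2+A^{-1}dx^2+s^2g_{\mathbb S^2}\Big),\qquad A=1-2mh,
\ee
where $m$ is the renormalized Hawking mass. AdS space corresponds to $m=\delta=0$. Radial light rays have coordinate speed $a:=Ae^{-\delta}$.

Let $v=\tanh u$ be the radial velocity of the fluid, measured by the observers at fixed $x$. We define a rescaled temperature $\theta\ge0$ and a weighted density $\rho$ by
$$
4\pi p=\theta^4\cos^4x,\qquad \rho:=s^2\theta^4,
$$
and we set
$$
E:=\rho\,(2\cosh2u+1),\qquad J:=2\rho\sinh2u,\qquad \Pi:=\rho\,(2\cosh2u-1).
$$
We work on an interval $I=(x_0,\pi/2)$. The case of interest is $x_0=0$, but an auxiliary reflecting wall at $x_0>0$ will be useful. As recalled in Section~\ref{BP}, the Einstein--Euler system reduces to
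\be\label{Euler}
\del_tE+\del_x(aJ)=0,\qquad \del_tJ+\del_x(a\Pi)=a\rho\,\Omega,
\ee
\be\label{Einstein}
m=\int_{x_0}^xE\,dx',\qquad \delta=\int_x^{\pi/2}\frac{h\,(E+\Pi)}{A}\,dx',
\ee
where
\be\label{Omega}
\Omega:=2\cot x+\frac{2(mh'-3h\rho)}A,\qquad \beta:=\frac{a_x}a=-\frac{2(mh'+h\rho)}A .
\ee
The reflecting condition is $v=0$ at $x=\pi/2$, and also at $x=x_0$ if $x_0>0$. Three constants occur repeatedly:
$$
c:=\frac1{\sqrt3},\qquad k:=\frac4{\sqrt3},\qquad \sigma:=k-2=0.309\ldots
$$

Admissible solutions are selected by a family of entropy pairs. For $b\in\RR$ let
$$
q=q_b:=\frac{2+\sqrt{1+3b^2}}4,\qquad \gamma=\gamma_b:=\frac b{4q-1},\qquad f_b:=\rho^qe^{bu},
$$
\be\label{pairs}
\eta_b:=f_b\,(\cosh u+\gamma\sinh u),\qquad \psi_b:=f_b\,(\sinh u+\gamma\cosh u).
\ee
We will see that smooth solutions satisfy $\del_t\eta_b+\del_x(a\psi_b)=\Gamma_b$, where
\be\label{Gamma}
\Gamma_b:=af_b\cosh u\,\big((1-q)\beta\,(v+\gamma)+q\,\Omega\,(\gamma-v/3)\big).
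\ee
As a function of $U:=(E,J)$, the entropy $\eta_b$ is convex when $|b|>1$. The function $\eta_0$ is concave, and is the physical entropy density up to a metric factor.

By a {\sl test function} we mean a $C^1$ function on $[0,T)\times\overline I$ whose support is compact and does not meet $\{x=0\}$. We call it {\sl interior} if it vanishes on $\del I$. Given initial data $U_0$, we write
$$
\Pcal_b(\varphi):=\eta_b\varphi_t+a\psi_b\varphi_x+\Gamma_b\varphi,\qquad
\Dcal_b(\varphi):=\iint\Pcal_b(\varphi)\,dxdt+\int_I\eta_b(U_0)\varphi(0,\cdot)\,dx .
$$
Finally, for $\lam\ge0$ we set $V_\lam:=E\,(\cosh u/s)^\lam$.

\begin{definition}[Entropy solutions]\label{def}
Let $0<T\le\infty$. Measurable functions $\rho\ge0$ and $u$ on $(0,T)\times I$, with the metric given by \eqref{metric} and \eqref{Einstein}, form an {\rm entropy solution} with data $U_0$ if the following conditions hold.
\begin{itemize}
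\item[(i)] For each $T'<T$, the function $A$ has a positive lower bound on $(0,T')\times I$, and $V_\lam\in L^\infty(0,T';L^n(I))$ for all $\lam<\sigma$ and $n<\infty$.
\item[(ii)] The equations \eqref{Euler} hold in the weak sense with data $U_0$, the first one for all test functions and the second one for interior test functions.
\item[(iii)] For every test function $\varphi\ge0$ and every $b>1$, one has $\Dcal_0(\varphi)\le0$ and $\Dcal_b(\varphi)+\Dcal_{-b}(\varphi)\ge0$. If $\varphi$ is interior, one also has $\Dcal_{\pm b}(\varphi)\ge0$.
\end{itemize}
\end{definition}

The boundary condition is contained in (ii) and (iii), since $J$, $\psi_0$, and $\psi_b+\psi_{-b}$ vanish when $v=0$. Classical solutions are entropy solutions, and so are piecewise smooth solutions with admissible shocks and bounded $\theta,u$. Condition (i) also allows the density to blow up at the center.

We measure the data by
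\be\label{norm}
\|U_0\|:=\mathop{\rm ess\,sup}_I\,(\theta_0\cosh u_0)^4
=\frac{4\pi}3\mathop{\rm ess\,sup}_I\frac{(1+r^2)^2\mu_0}{(1-v_0^2)^2}.
\ee
The decay $\mu_0=O(r^{-4})$ is that of the static solutions. Our main results are as follows.

\begin{theorem}[Nonlinear stability]\label{stability}
There are absolute constants $\eps_0,C>0$ with the following property. Let $0\le x_0<\pi/2$ and $\|U_0\|\le\eps\le\eps_0$. Then every entropy solution with data $U_0$ satisfies, on its whole interval of existence,
\be\label{main1}
0\le m\le C\eps\,s^{1+\sigma},\qquad 0\le1-A\le C\eps\,s^\sigma\cos^3x,\qquad 0\le\delta\le C\eps\cos^3x .
\ee
Moreover, for all $\lam<\sigma$ and $n<\infty$, and almost everywhere,
\be\label{main2}
\rho\,e^{-ku}\le C\eps\,s^\sigma,\qquad \|V_\lam(t)\|_{L^n(I)}\le C_{\lam,n}\,\eps,
\ee
where $C_{\lam,n}$ depends only on $\lam$ and $n$.
\end{theorem}

\begin{theorem}[Global existence]\label{existence}
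Let $x_0=0$. All measurable data with $\|U_0\|\le\eps_0$ admit an entropy solution defined for all $t\ge0$.
\end{theorem}

By \eqref{main1}, the ratio $2m/r$ is at most $C\eps$ for all time, and it tends to zero uniformly at the center. No sphere is trapped, and every outgoing radial light ray reaches infinity within a bounded coordinate time. The proper time along the center is infinite, and so is the conformal time along infinity.

We point out the limits of these statements. The norm \eqref{norm} involves no derivative, but it is stronger than the scale-invariant norms used by Moschidis, and we make no claim in those topologies. We do not prove uniqueness; this is why Theorem~\ref{stability} is stated for all entropy solutions. Nor do we prove convergence to a static state.

\subsection{Main ideas for the proof}

The total mass and the initial total entropy are
$$
M:=\int_IE(0,x)\,dx,\qquad S_0:=\int_I(\omega\eta_0)(0,x)\,dx,\qquad \omega:=(s/A)^{1/2}.
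$$
Since $A\le1$, we have $\omega\eta_0\ge s^2\theta^3\cosh u$, whereas $E\le4s^2\theta^4\cosh^2u$. This proves the following fact, which explains the choice of norm.

\begin{lemma}[Mass per unit entropy]\label{ratio}
If $\|U_0\|\le\eps$, then $M\le4\eps^{1/4}S_0$.
\end{lemma}

Mass is conserved and entropy cannot decrease, so this bound on the mean temperature persists. The main task is to turn it into a pointwise bound.
\begin{itemize}
\item {\sl Outgoing waves.} A sound wave traveling from the center to infinity crosses an amount $M$ of mass and at least an amount $S_0$ of entropy. It must therefore meet fluid with $\theta\cosh u\lesssim M/S_0$, and there its Riemann invariant is $O(\eps)$. This bounds the wave that arrives at the boundary, independently of what happened at the center. In particular, no constant accumulates from one reflection to the next.
\item {\sl Incoming waves.} Up to gravitational terms, the weighted invariant $s^{-\sigma}\rho e^{-ku}$ obeys a maximum principle. The energy equation then gives $m\lesssim\eps s^{1+\sigma}$. The essential point is that $\sigma>0$.
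\item {\sl Self-gravity.} Along a sound wave, the terms quadratic in the density are bounded by $|dm|/s$. They are absorbed by a weight depending on $m$, which is bounded because $\sigma>0$.
\item {\sl Compactness.} We use the Lax--Friedrichs scheme for $x_0>0$ and then let $x_0\to0$. In both limits the Young measure is reduced by means of an explicit entropy kernel.
\end{itemize}

Several tools come from earlier work. Recovering Riemann invariants from exponential entropies is due to Lax (1971). The pairs \eqref{pairs} are relativistic versions of those of Huang and Wang (2003). Radial weights on Riemann invariants appear in Tsuge (2006), and removal of a shrinking ball in Chen and Perepelitsa (2015). Our weights play the role of the interaction potentials of Glimm (1965) and Bony (1987). For linear pressure laws, the use of homogeneity in the density and of a discontinuous entropy kernel comes from LeFloch and Shelukhin (2005) and LeFloch and Yamazaki (2007). Our kernel is supported on a half-plane, like those of Serre (1986) and Perthame and Tzavaras (2000).

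\section{Basic properties of the model}\label{BP}

\subsection{Reduction of the field equations}

For the metric \eqref{metric}, the $tt$, $tx$, and $xx$ components of $G_{\alpha\alpha'}-3g_{\alpha\alpha'}=8\pi T_{\alpha\alpha'}$ are
\be\label{constraints}
m_x=E,\qquad m_t=-aJ,\qquad \delta_x=-h(E+\Pi)/A .
\ee
With no mass at $x_0$ and the normalization $\delta(t,\pi/2)=0$, they give \eqref{Einstein} and the first equation in \eqref{Euler}. As in Groah and Temple (2004), the angular Einstein equation is replaced by the radial Euler equation, to which it is equivalent by the Bianchi identity.

The stress-energy tensor is trace-free, so the Euler equations are conformally invariant. Written in the metric $\cos^2x\,g$, the radial one reads
$$
\del_t\Big(\frac JA\Big)+\del_x\Big(\frac{a\Pi}A\Big)
=\frac aA\Big(2\rho\cot x-E\,\frac{a_x}a+(E-\Pi)\frac{A_x}{2A}\Big).
$$
By \eqref{constraints} we have $A_t=2ahJ$ and $A_x=-2(mh'+hE)$. Using also $E-\Pi=2\rho$ and $E\Pi-J^2=3\rho^2$, we obtain \eqref{Omega} and the second equation in \eqref{Euler}. For later use, note that
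\be\label{hbounds}
0<a\le A\le1,\qquad 0\le h\le\frac1s,\qquad |h'|=\frac{(1+2s^2)\cos^2x}{s^2}\le\frac{3\cot x}s .
\ee

\subsection{State space and Riemann invariants}

Let $F(U):=(J,\Pi)$. The planar system
\be\label{flat}
\del_tU+\del_xF(U)=0
\ee
has the wave speeds $(v\pm c)/(1\pm cv)$ and the Riemann invariants $\rho e^{\pm ku}$. We write
$$
W(U):=\rho\,e^{k|u|}.
$$
From the identities
\be\label{null}
E\pm J=\rho\,(2e^{\pm2u}+1),\qquad J\pm\Pi=\pm\rho\,(2e^{\pm2u}-1),
\ee
we see that the derivative in $u$ of $\ln(E+J)-\ln(E-J)$ is at least $4/3$. Hence $(\rho,u)\mapsto U$ maps $(0,\infty)\times\RR$ diffeomorphically onto the cone $\{E>|J|\}$, and $(\ln\rho,u)$ is a globally Lipschitz function of $\ln(E\pm J)$. Adding the vacuum, we obtain the convex state space
$$
\Ccal:=\{E>|J|\}\cup\{0\}.
$$
The functions $F$, $W$, $\eta_b$, $\psi_b$, and $V_\lam$ are set to zero at the vacuum.

Since $\rho$ and $|J\pm\Pi|$ are at most $E\pm J$, the Lipschitz property has the following consequence.

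\begin{lemma}[Effect of the source terms]\label{source}
Let $\rho>0$ and let $\alpha:=|\alpha_1|+|\alpha_2|\le1/2$. Along the segment $U+\vartheta\,\big(\alpha_1F(U)+\alpha_2(0,\rho)\big)$, $0\le\vartheta\le1$, the density stays positive, and the derivatives of $\ln\rho$ and $u$ with respect to $\vartheta$ are at most $C\alpha$ in absolute value, with $C$ an absolute constant.
\end{lemma}

\section{Derivation of additional balance laws}

\subsection{Entropy pairs}

It is convenient to introduce $\zeta:=\sqrt3\,b+\sqrt{1+3b^2}>0$, so that
\be\label{zeta}
b=\frac{\zeta-\zeta^{-1}}{2\sqrt3},\qquad q=\frac{4+\zeta+\zeta^{-1}}8,\qquad \gamma=c\,\frac{\zeta-1}{\zeta+1}.
\ee
Thus $\gamma_b$ is odd and increasing in $b$, with $|\gamma_b|<c$, $\gamma_1=1/3$, and $\gamma_4=1/2$. In particular $|\psi_b|\le\eta_b$. For $b\ge1$, the relation $(4q-1)(4q-3)=3b^2$ shows that
\be\label{sigmab}
\sigma_b:=\frac{2\gamma-2/3}{1+\gamma}=\frac{b+1}q-2 .
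\ee
As $b$ increases from $1$ to $\infty$, the number $\sigma_b$ increases from $0$ to $\sigma$. Consequently $b+1\le kq$ and $b/q\to k$.

\begin{lemma}[Entropy pairs]\label{entropies}
Each $(\eta_b,\psi_b)$ is an entropy pair for \eqref{flat}, and smooth solutions of \eqref{Euler} satisfy $\del_t\eta_b+\del_x(a\psi_b)=\Gamma_b$. On $\Ccal$, the function $\eta_b$ is strictly convex for $|b|>1$, the function $\eta_0$ is concave, and $W$ is convex. For $b\ge1$ one has, with constants depending on $b$,
\be\label{size}
\eta_b+\eta_{-b}\asymp\rho^qe^{(b+1)|u|}\asymp\big(E\cosh^{\sigma_b}u\big)^q .
\ee
\end{lemma}

\begin{proof}
Let $D=\cosh u\,\del_t+\sinh u\,\del_x$ and $D^\perp=\sinh u\,\del_t+\cosh u\,\del_x$. For smooth solutions, \eqref{flat} is equivalent to
$$
\tfrac34D\ln\rho+D^\perp u=0,\qquad Du+\tfrac14D^\perp\ln\rho=0 .
$$
It follows that
$$
\del_t\eta_b+\del_x\psi_b=f_b\big((1+b\gamma-4q/3)\,D^\perp u+(b+\gamma-4q\gamma)\,Du\big),
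$$
and both coefficients vanish by the definition of $q$ and $\gamma$. Differentiating \eqref{pairs} with respect to $U$, we find
\be\label{gradient}
\nabla\eta_b=\frac{qf_b\cosh u}\rho\,\Big(\frac13-\gamma v,\ \gamma-\frac v3\Big),\qquad \nabla\eta_b\cdot F=q\psi_b,
\ee
\be\label{hessian}
\nabla^2\eta_b(dU,dU)=8q(q-1)f_b\cosh u\sum_\pm\Big(1\pm\frac\gamma c\Big)(1\pm cv)\Big(\frac{d\rho}{4\rho}\pm c\,du\Big)^2 .
\ee
The system \eqref{Euler} can be written $U_t+aF_x=-a\beta F+(0,a\rho\Omega)$, so \eqref{gradient} gives \eqref{Gamma}. The convexity and concavity of $\eta_b$ follow from \eqref{hessian} and, on rays through the vacuum, from homogeneity. The estimate \eqref{size} follows from \eqref{sigmab}. Finally, $(\eta_b+\eta_{-b})^{1/q}$ is homogeneous of degree one and has convex sublevel sets for $b>1$. It is therefore convex, and it tends to $W$ as $b\to\infty$.
\end{proof}

For vectors in $\RR^2$ we write $(\eta,\psi)\wedge(\eta',\psi'):=\eta\psi'-\psi\eta'$. The currents $X_b:=(\eta_b,\psi_b)$ satisfy
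\be\label{wedge}
X_b\wedge X_{b'}=(\gamma_{b'}-\gamma_b)f_bf_{b'},\qquad U\wedge X_b=f_b\,\rho\cosh u\,(3\gamma_b-v).
\ee

\subsection{Mass and physical entropy}

We now consider an entropy solution, and introduce the entropy located outside the sphere $x$,
$$
\Sigma(t,x):=\int_x^{\pi/2}\omega\eta_0\,dx' .
$$

\begin{lemma}[Mass and entropy functions]\label{potentials}
The function $m$ is continuous, belongs to $W^{1,n}((0,T')\times I)$ for all $T'<T$ and $n<\infty$, and satisfies
$$
m_x=E,\qquad m_t=-aJ,\qquad m(t,x_0)=0,\qquad m(t,\pi/2)=M .
$$
Moreover, $\Sigma(t,x_0)\ge S_0$ for almost every $t$, and $\Sigma_t\ge a\omega\psi_0$ in the sense of distributions.
\end{lemma}

\begin{proof}
If $x_0=0$, condition (i) and H\"older's inequality give
\be\label{qualitative}
m(t,x)\le C(T',\lam)\,x^{1+\lam},\qquad t\le T',\quad\lam<\sigma .
\ee
Cutting off a function at distance $\kappa$ from the center thus produces an error $O(\kappa^\lam)$ in the energy equation. That equation therefore holds for functions that do not vanish at the center, and the assertions on $m$ follow.

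Away from the center, the coefficients of $\Dcal_b$ belong to every $L^n$. By density, condition (iii) extends to non-negative $H^1$ functions with the same restrictions on support and traces. We may thus use $\omega\varphi$ in $\Dcal_0$. Since
$$
\eta_0\,\del_t\ln\omega+a\psi_0\,\del_x\ln\omega=a\psi_0\Big(\frac{\cot x}2+\frac{mh'-h\rho}A\Big)=-\Gamma_0,
$$
we obtain, for $\varphi\ge0$,
$$
\iint\omega\,(\eta_0\varphi_t+a\psi_0\varphi_x)\,dxdt+\int_I(\omega\eta_0\varphi)(0,\cdot)\,dx\le0 .
$$
The restriction at the center can again be removed, because $\eta_0\le E^{3/4}$. Taking $\varphi=\varphi(t)$ gives $\Sigma(t,x_0)\ge S_0$. Taking for $\varphi$ the primitive in $x$ of a non-negative function with compact support gives the inequality for $\Sigma_t$.
\end{proof}

\subsection{Weighted entropy inequalities}

The next lemma allows different weights for outgoing and incoming waves. At each wall, the arriving wave must carry at least the weight of the reflected one.

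\begin{lemma}[Weighted inequality]\label{weighted}
Let $b>1$ and $T'<T$. Let $\varphi_\pm\ge0$ be functions on $(0,T')\times I$ which are of class $H^1$ away from $x=0$, and satisfy $\varphi_+\ge\varphi_-$ at $x=\pi/2$. If $x_0>0$, assume that $\varphi_-\ge\varphi_+$ at $x=x_0$. If $x_0=0$, assume that $\varphi_\pm=O(s^{-\lam q})$ for some $\lam<\sigma$. Suppose that
$$
\Pcal_b(\varphi_+)+\Pcal_{-b}(\varphi_-)\le Y
$$
for an integrable function $Y\ge0$. Then $N(t):=\int_I(\varphi_+\eta_b+\varphi_-\eta_{-b})\,dx$ satisfies
$$
N(t)\le N(0)+\int_0^t\!\int_IY\,dxdt'\qquad\text{for almost every }t<T' .
$$
\end{lemma}

\begin{proof}
We first show that $\Dcal_b(\varphi)\ge0$ for every test function $\varphi\ge0$ vanishing at $x_0$. Let $H_\kappa(x)$ be a smooth non-decreasing function which is zero for $x\le\pi/2-\kappa$ and equals one at $\pi/2$. By (iii),
$$
\Dcal_b(\varphi)\ge\Dcal_b(H_\kappa\varphi)\ge\tfrac12(\Dcal_b-\Dcal_{-b})(H_\kappa\varphi)
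=\tfrac12\iint a(\psi_b-\psi_{-b})\,\varphi H_\kappa'\,dxdt+o(1)
$$
as $\kappa\to0$. The claim follows, since
$$
\psi_b-\psi_{-b}=2\rho^q(\sinh bu\,\sinh u+\gamma\cosh bu\,\cosh u)\ge0 .
$$
In the same way, $\Dcal_{-b}(\varphi)\ge0$ when $\varphi\ge0$ vanishes at $\pi/2$. Both facts extend to $H^1$ by density.

Suppose that $\varphi_\pm$ vanish near $t=T'$ and near $x=0$, and put $\varphi_0=\min(\varphi_+,\varphi_-)$. Then
$$
\Dcal_b(\varphi_+)+\Dcal_{-b}(\varphi_-)=(\Dcal_b+\Dcal_{-b})(\varphi_0)+\Dcal_b(\varphi_+-\varphi_0)+\Dcal_{-b}(\varphi_--\varphi_0)\ge0 .
$$
In general we multiply $\varphi_\pm$ by a cut-off in time and, if $x_0=0$, by a cut-off at distance $\kappa$ from the center. Choose $\max(\lam,\sigma_b)<\lam'<\sigma$. By \eqref{size}, the second cut-off produces an error of at most
$$
C\kappa^{(\lam'-\lam)q-1}\int_0^{T'}\!\!\int_0^{2\kappa}V_{\lam'}^q\,dxdt,
$$
which tends to zero by (i) and H\"older's inequality.
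\end{proof}

Most of our weights have the form $e^{q\Phi}$ with $\Phi=\Phi(t,x,m)$. By \eqref{Gamma}, \eqref{wedge}, and Lemma~\ref{potentials},
\be\label{PL}
\Pcal_b(e^{q\Phi})=q\,a\,e^{q\Phi}f_b\cosh u\ \Lcal_b\Phi,
\ee
where, for either sign of $b$,
\be\label{L}
\Lcal_b\Phi:=\frac{1+\gamma_bv}a\,\Phi_t+(v+\gamma_b)\,\Phi_x+\rho\,(3\gamma_b-v)\,\Phi_m+2\Big(\gamma_b-\frac v3\Big)\cot x+R_b .
\ee
The remainder collects the gravitational terms:
$$
R_b:=\frac{1-q}q\,\beta\,(v+\gamma_b)+(\Omega-2\cot x)\Big(\gamma_b-\frac v3\Big).
$$
If $|b|\ge1$ and $A\ge1/2$, then \eqref{Omega} and \eqref{hbounds} give
\be\label{R}
|R_b|\le12\,m|h'|+20\,h\rho\le36\Big(\frac\rho s+\frac ms\cot x\Big).
\ee

\subsection{Entropy kernel}

The last property of the entropies will be used only in Section~\ref{Young}. For $\rho>0$ we set
$$
y:=\tfrac18(\ln\rho+ku),\qquad z:=\tfrac18(\ln\rho-ku),\qquad
e_\pm:=(\cosh u,\sinh u)\pm c\,(\sinh u,\cosh u).
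$$
At the vacuum we put $y=z=-\infty$. Define
$$
B_j(w,z):=\sum_{i\ge0}\frac{z^iw^{i+j}}{i!\,(i+j)!},\qquad j=0,1,
$$
and, for a parameter $\xi$,
$$
\Theta(\xi):=\sqrt\rho\,\big(B_0(y-\xi,z)\,e_++B_1(y-\xi,z)\,e_-\big),\qquad \chi(\xi):=\Theta(\xi)\one_{y>\xi}.
$$
Both are set to zero at the vacuum. The function $\Theta$ is entire in $\xi$, while the kernel $\chi$ jumps at $\xi=y$.

\begin{lemma}[Entropy kernel]\label{kernel}
If $b$ and $\zeta$ are related by \eqref{zeta}, then
\be\label{laplace}
\int_\RR e^{\zeta\xi}\chi(\xi)\,d\xi=\frac{\zeta+1}{\zeta^2}X_b,\qquad
\int_\RR e^{\zeta\xi}|\chi(\xi)|\,d\xi\le C_\zeta\sqrt\rho\,e^{|u|+\zeta y+|z|/\zeta}.
\ee
For $y$ bounded from below and $\xi$ in a bounded subset of $\mathbb C$,
\be\label{domination}
|\Theta(\xi)|\le C\sqrt\rho\,e^{|u|+5y+|z|/4}.
\ee
Finally, if $\xi<y\le\xi'\le\xi+1$, then
\be\label{expansion}
\Theta(\xi)\wedge\Theta(\xi')=2c\,\rho\,\Big(\xi'-\xi+O\big((\xi'-\xi)^2e^{4\sqrt{|z|}}\big)\Big).
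\ee
\end{lemma}

\begin{proof}
By \eqref{zeta} we have $(\zeta+1)X_b=\sqrt\rho\,e^{\zeta y+z/\zeta}(\zeta e_++e_-)$. Integration term by term gives $\int_0^\infty e^{-\zeta w}B_j(w,z)\,dw=\zeta^{-1-j}e^{z/\zeta}$. Together with $|B_j(w,z)|\le B_j(|w|,|z|)$, this proves \eqref{laplace}. The estimate \eqref{domination} follows from
$$
|B_j(w,z)|\le|w|^je^{2\sqrt{|wz|}}\le|w|^je^{4|w|+|z|/4}.
$$
For $|w|\le1$ we have $B_j=w^j\big(1+O(|w|e^{2\sqrt{|z|}})\big)$. Since $e_+\wedge e_-=-2c$, this yields \eqref{expansion}.
\end{proof}

\section{Uniform estimates for entropy solutions}\label{UE}

This section contains the proof of Theorem~\ref{stability}. We may assume that $M>0$, since otherwise the solution is the vacuum. Unless stated otherwise, $C$ denotes an absolute constant.

We first work on a time interval on which
\be\label{bootstrap}
m\le10^{-3}s^{5/4}.
\ee
On such an interval $A\ge3/4$, and an integration by parts in \eqref{Einstein} gives
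\be\label{deltabound}
\delta\le4\cos^3x\int_x^{\pi/2}\frac{m_x}s\,dx'\le4\cos^3x\,\Big(M+\int_I\frac{m\cos x'}{\sin^2x'}\,dx'\Big)\le\frac1{50}.
\ee
In particular $a\ge1/2$.

The gravitational terms will be absorbed by the function
$$
G(x,m):=\tfrac45\big(10^3m+s^{5/4}\big)^{1/5}.
$$
Under \eqref{bootstrap} we have $0\le G\le1$, and its partial derivatives satisfy
\be\label{G}
\frac{80}s\le G_m\le\frac{160}s,\qquad \frac{s^{1/4}}{10}\cot x\le G_x\le\frac{s^{1/4}}5\cot x .
\ee
Comparing with \eqref{R}, we obtain
\be\label{absorb}
|R_b|+\frac\rho s\le\frac12\big(\rho\,G_m+G_x\big),\qquad |b|\ge1 .
\ee
In the rest of this section $b\ge4$ and $\gamma=\gamma_b$, so that
\be\label{gammabounds}
1/2\le\gamma<c,\qquad 3\gamma\pm v\ge1/2 .
\ee

\begin{lemma}[Maximum principle]\label{maxprinciple}
If $\eps_0$ is small enough and \eqref{bootstrap} holds on $[0,T_1)$, then $\rho e^{-ku}\le C\eps s^\sigma$ almost everywhere on $(0,T_1)\times I$.
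\end{lemma}

\begin{proof}
We will apply Lemma~\ref{weighted} and let $b\to\infty$.

{\sl Step 1. The incoming weight.} Set
$$
\varphi_-:=e^{q\Phi_-},\qquad \Phi_-:=-\sigma_b\ln s+G(x,m).
$$
By \eqref{sigmab} we have $(2-\sigma_b)\gamma=\sigma_b+2/3$. Hence \eqref{L} gives
$$
\Lcal_{-b}\Phi_-=-\big(\sigma_b+\tfrac23\big)(1+v)\cot x+(v-\gamma)G_x-\rho\,(3\gamma+v)G_m+R_{-b}.
$$
Using \eqref{absorb}, \eqref{gammabounds}, and $G_x\le\frac15\cot x$, we deduce that
\be\label{incoming}
\Lcal_{-b}\Phi_-\le-\tfrac23(1+v)\cot x+v\,G_x\le0 .
\ee
At $x=\pi/2$ we have $\varphi_-\le e^q$.

{\sl Step 2. The outgoing weight.} We compare the entropy and the mass outside the sphere $x$ by means of
$$
\Xi:=\frac\Sigma{S_0}-\frac{M-m}{2M}.
$$
By Lemma~\ref{potentials}, $\Xi=0$ at $x=\pi/2$ and $\Xi\ge1/2$ at $x=x_0$. Fix a smooth non-increasing function $H$ which equals one on $(-\infty,0]$ and zero on $[1/4,\infty)$, and set
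$$
\varphi_+:=H(\Xi)\,e^{q\Phi_+},\qquad \Phi_+:=2-\frac mM-2\ln s .
$$
Then $\varphi_+=e^q$ at $x=\pi/2$, and $\varphi_+=0$ at $x=x_0$.

This weight is supported away from the center. Indeed, $\eta_0\le E^{3/4}$ and H\"older's inequality give
\be\label{innerentropy}
S_0-\Sigma(t,x)\le\int_{x_0}^x\omega\eta_0\,dx'\le(2s)^{1/2}M^{3/4}x^{1/4}\le2(Ms)^{3/4}.
\ee
If $\Xi<1/4$, then $\Sigma<3S_0/4$, so that $(Ms)^{3/4}\ge S_0/8$. By Lemma~\ref{ratio}, it follows that
\be\label{support}
M\le2^{20}\eps\,s^3\qquad\text{where }\Xi<1/4 .
\ee
We choose $\eps_0\le2^{-20}/144$, so that $M/s\le1/144$ on this set.

We now compute as if $\Sigma$ were of class $H^1$; this is justified in Step~5. We have
\be\label{twoterms}
\Pcal_b(\varphi_+)=H(\Xi)\,\Pcal_b(e^{q\Phi_+})+H'(\Xi)\,e^{q\Phi_+}\big(\eta_b\Xi_t+a\psi_b\Xi_x\big).
\ee
Observe also that
\be\label{weightsize}
e^{q\Phi_+}f_b\le e^{2q}\,\theta^{4q}e^{bu}.
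\ee
Below, $C_*$ denotes constants that may depend on $M$, $S_0$, and $\eps$, but not on $b$.

{\sl Step 3. The first term in \eqref{twoterms}.} Where $\Xi<1/4$, the bound \eqref{R} gives $|R_b|\le\rho/(4M)+\frac14\cot x$. Therefore
$$
\Lcal_b\Phi_+=-\frac83\,v\cot x-\frac{\rho\,(3\gamma-v)}M+R_b\le\Big(\frac14-\frac83v\Big)\cot x-\frac\rho{4M}.
$$
This is at most $3/s$, hence at most $C_*$ by \eqref{support}. It can be positive only if $u\le1$ and $\rho\le12M/s$. At such points, \eqref{support} gives $\theta^4\le12M/s^3\le C\eps$, and moreover $e^{bu}\cosh u\le e^{b+1}\le e^{4q}$. By \eqref{PL} and \eqref{weightsize}, the first term in \eqref{twoterms} is everywhere at most $C_*q\,(C\eps)^q$.

{\sl Step 4. The second term in \eqref{twoterms}.} We use Lemma~\ref{potentials} and \eqref{wedge}, followed by \eqref{gammabounds} and $\gamma\omega\le s^{1/2}$:
$$
\aligned
\eta_b\Xi_t+a\psi_b\Xi_x
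&\ge af_b\Big(\frac{\rho\cosh u\,(3\gamma-v)}{2M}-\frac{\gamma\,\omega\rho^{3/4}}{S_0}\Big)\\
&\ge af_b\,s^2\theta^3\Big(\frac{\theta\cosh u}{4M}-\frac1{S_0}\Big).
\endaligned
$$
Since $H'\le0$, the second term can be positive only where
$$
\theta\cosh u<4M/S_0\le16\,\eps^{1/4}.
$$
There, $\theta^{4q}e^{bu}\le(2\theta\cosh u)^{4q}\le(C\eps)^q$. By \eqref{weightsize}, the second term is everywhere at most $C_*(C\eps)^q$.

{\sl Step 5. Regularization.} Replace $\Sigma$ by its time average $\Sigma^\kappa(t,x):=\kappa^{-1}\int_t^{t+\kappa}\Sigma(t',x)\,dt'$. This function is of class $H^1$. It vanishes at $\pi/2$, is at least $S_0$ at $x_0$, and satisfies $S_0-\Sigma^\kappa\le2(Ms)^{3/4}$. The boundary values of $\varphi_+$ and the property \eqref{support} are therefore unchanged. Furthermore,
$$
\Sigma^\kappa_x=-(\omega\eta_0)^\kappa,\qquad \Sigma^\kappa_t\ge(a\omega\psi_0)^\kappa .
$$
Both right-hand sides, as well as $\Sigma^\kappa$, converge in every $L^n$ as $\kappa\to0$. Since $\eta_bH'\le0$, the bounds of Steps~3 and~4 hold for the regularized weight up to an error that tends to zero in $L^1$.

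{\sl Step 6. Conclusion.} Both weights are at most $e^{2q}s^{-2q}$. At $t=0$, since $b+1\le4q$,
\be\label{initial}
s^{-2q}\eta_{\pm b}\le2\,(\theta_0e^{|u_0|})^{4q}\le2\,(16\eps)^q .
\ee
We apply Lemma~\ref{weighted}, discard the non-negative term $\varphi_+\eta_b$ at time $t$, and let $\kappa\to0$. For almost every $t<T_1$ and all integers $b\ge4$, this gives
$$
\int_I\big(s^{-\sigma_b}\rho\,e^{-bu/q}\big)^q(t,x)\,dx\le C_*(1+t)\,q\,(C\eps)^q .
$$
Now take the $q$-th root and let $b\to\infty$. The factor $(C_*(1+t)q)^{1/q}$ tends to one, while $\sigma_b\to\sigma$ and $b/q\to k$. The lemma follows.
\end{proof}

Lemma~\ref{maxprinciple} says little about fluid moving rapidly outward. Such fluid, however, carries mass away from the center.

\begin{lemma}[Non-concentration of mass]\label{mass}
Under the assumptions of Lemma~\ref{maxprinciple}, one has $m\le C\eps s^{1+\sigma}$ on $[0,T_1)\times I$.
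\end{lemma}

\begin{proof}
If $u\ge1$, then $J\ge E/2$. If $u\le1$, then $|J|\le E\le C\rho e^{-ku}\le C\eps s^\sigma$, because $k>2$. As $1/2\le a\le1$, we have in all cases
$$
aJ\ge E/4-C\eps s^\sigma .
$$
Fix $x_1\in I$ and let $Q(t):=\int_Ie^{-x/x_1}E\,dx$. By the energy equation,
$$
Q'=-\frac1{x_1}\int_Ie^{-x/x_1}aJ\,dx\le-\frac Q{4x_1}+C\eps x_1^\sigma .
$$
Initially $E\le4\eps s^2$, so $Q(0)\le C\eps x_1^3$. Hence $Q(t)\le C\eps x_1^{1+\sigma}$ for all $t<T_1$. It remains to note that $m(t,x_1)\le e\,Q(t)$.
\end{proof}

We can now remove the assumption \eqref{bootstrap}. The function $m/s^{5/4}$ is continuous on $[0,T)\times\overline I$. At the center this follows from \eqref{qualitative}, since $\sigma>1/4$. At $t=0$ this function is at most $C\eps$, and by Lemma~\ref{mass} it remains at most $C\eps$ as long as it does not exceed $10^{-3}$. If $C\eps_0<10^{-3}$, then \eqref{bootstrap} holds on all of $[0,T)$. Lemmas~\ref{maxprinciple} and~\ref{mass} and the estimate \eqref{deltabound} then give \eqref{main1} and the first part of \eqref{main2}. The next lemma completes the proof of Theorem~\ref{stability}.

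\begin{lemma}[Higher integrability]\label{higher}
For every $b\ge4$ and almost every $t<T$, one has $\|V_{\sigma_b}(t)\|_{L^q(I)}\le C_b\,\eps$.
\end{lemma}

This suffices, because $V_\lam$ increases with $\lam$, while $\sigma_b\to\sigma$ and $q\to\infty$.

\begin{proof}
Here the constants may depend on $b$. Let $\lam:=(\sigma_b+\sigma)/2$ and
$$
\varphi_+=\varphi_-:=e^{q\Phi},\qquad \Phi:=t/8-x-\lam\ln s-G(x,m).
$$
By \eqref{G} and \eqref{absorb}, we have $|\Lcal_{\pm b}\Phi|\le C(1+\rho)/s$. More precisely,
$$
\aligned
\Lcal_b\Phi={}&\frac{1+\gamma v}{8a}+\Big((2-\lam)\gamma-\big(\lam+\tfrac23\big)v\Big)\cot x\\
&-(v+\gamma)(1+G_x)-\rho\,(3\gamma-v)G_m+R_b .
\endaligned
$$
At $v=1$, the coefficient of $\cot x$ equals $-(\lam-\sigma_b)(1+\gamma)$. For $v$ close to one, \eqref{absorb} therefore gives
$$
\Lcal_b\Phi\le-(\lam-\sigma_b)\cot x-\frac12-\frac\rho s\le-\frac{1+\rho}{Cs}.
$$
Since $f_{-b}=e^{-2bu}f_b$, there is a number $u_1$, depending only on $b$, such that $f_b\Lcal_b\Phi+f_{-b}\Lcal_{-b}\Phi\le0$ for $u\ge u_1$.

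For $u\le u_1$, Lemma~\ref{maxprinciple} gives $W\le C\eps s^\sigma$. Then $\rho\le C$ and $f_{\pm b}\cosh u\le W^q\le C\eps^qs^{\sigma q}$. Thus, in all cases,
$$
\Pcal_b(e^{q\Phi})+\Pcal_{-b}(e^{q\Phi})\le C\eps^q\,e^{qt/8}s^{(\sigma-\lam)q-1},
$$
and the right-hand side is integrable in $x$. We apply Lemma~\ref{weighted}, use \eqref{initial}, and divide by $e^{qt/8}$. This gives
$$
\int_Is^{-\lam q}(\eta_b+\eta_{-b})(t,x)\,dx\le C\eps^q,
$$
and we conclude by \eqref{size}.
\end{proof}

To continue solutions when $x_0>0$, we also need a bound on both Riemann invariants. It does not have to be uniform.

\begin{lemma}[Sup norm bound with an inner wall]\label{rough}
If $x_0>0$ in Theorem~\ref{stability}, then $W\le C\eps\,e^{Lt}$ almost everywhere, where $C$ and $L$ depend only on $x_0$.
\end{lemma}

\begin{proof}
Take $\varphi_\pm=e^{q\Phi_\pm}$ with
$$
\Phi_\pm:=-Lt\mp\frac{72}{\sin x_0}\Big(m-M\,\frac{x-x_0}{\pi/2-x_0}\Big).
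$$
The two weights agree at both walls. By \eqref{gammabounds}, the derivative in $m$ contributes at most $-36\rho/\sin x_0$ to $\Lcal_{\pm b}\Phi_\pm$, and this absorbs the first term in \eqref{R}. Hence $\Lcal_{\pm b}\Phi_\pm\le-(1-c)L+C(x_0)$, which is negative for large $L$, uniformly in $b$. We apply Lemma~\ref{weighted} with $Y=0$, take the $q$-th root, and let $b\to\infty$.
\end{proof}

\section{The Lax--Friedrichs scheme with an inner wall}\label{LF}

In this section $x_0>0$ is fixed. We use the following compactness theorem, whose proof is given in Section~\ref{Young} and is independent of the present section.

\begin{theorem}[Compactness]\label{compactness}
Let $U_l$ and $a_l$ be sequences of measurable functions on an open subset of $\RR^2$, with values in $\Ccal$ and in $[a_*,1]$ respectively, where $a_*>0$. Assume that
\begin{itemize}
\item $E_l\cosh^\lam u_l$ is bounded in $L^n_{\rm loc}$ for all $\lam<\sigma$ and $n<\infty$;
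\item $\del_xa_l$ is bounded in $L^2_{\rm loc}$;
\item $\del_t\eta_b(U_l)+\del_x(a_l\psi_b(U_l))$ is relatively compact in $H^{-1}_{\rm loc}$ for all $|b|>1$.
\end{itemize}
Then a subsequence of $U_l$ converges almost everywhere to a function $U$ with values in $\Ccal$. Along it, $U_l$, $F(U_l)$, and all $X_b(U_l)$ converge in every $L^n_{\rm loc}$, $n<\infty$, to $U$, $F(U)$, and $X_b(U)$.
\end{theorem}

The last hypothesis will be checked with Murat's lemma (Murat, 1981): a sequence that is bounded in $W^{-1,n}_{\rm loc}$ for some $n>2$, and locally bounded in the space of measures, is relatively compact in $H^{-1}_{\rm loc}$.

We also use the solution of the planar Riemann problem, due to Smoller and Temple (1993); see also Lemma~5.1 of LeFloch and Yamazaki (2007).

\begin{lemma}[Riemann problem]\label{riemann}
For any two states $U_-,U_+$ with positive density, the Riemann problem for \eqref{flat} has a self-similar solution with positive density. Its waves have speeds in $(-1,1)$, and it satisfies the entropy inequality for every convex entropy pair.
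\end{lemma}

The mean value of this solution over $-2<x/t<2$ is
$$
\overline U:=\tfrac12(U_-+U_+)-\tfrac14\big(F(U_+)-F(U_-)\big).
$$
The solution equals $U_-$ on $(-2,-1)$ and $U_+$ on $(1,2)$. Replacing it on these two intervals by $(U_-+U_+)/2$ and applying Jensen's inequality, we find for every convex pair $(\eta,\psi)$ that
\be\label{jensen}
\eta(\overline U)\le\tfrac12\big(\eta(U_-)+\eta(U_+)\big)-\tfrac14\big(\psi(U_+)-\psi(U_-)\big)-\tfrac12d,
\ee
where
$$
d:=\tfrac12\big(\eta(U_-)+\eta(U_+)\big)-\eta\big(\tfrac12(U_-+U_+)\big)\ge0 .
$$
Taking $\eta=\eta_b+\eta_{-b}$ and letting $b\to\infty$, we also get $W(\overline U)\le\max W(U_\pm)$.

\begin{lemma}[Local existence]\label{local}
Let $x_0>0$, and let the data satisfy $W\le R$ and $A\ge3/4$. Then there is an entropy solution with bounded $W$ on a time interval whose length depends only on $x_0$ and $R$.
\end{lemma}

\begin{proof}
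{\sl The scheme.} Divide $I$ into cells of length $\Delta$, and let the time step be $\tau=\Delta/8$. The initial values are the cell averages of $U_0$ plus $(\Delta,0)$. They have positive density, and $W\le R+\Delta$ since $W$ is convex and homogeneous.

Given the values $U_j$ at one time level, compute $m,A,\delta,a,\beta,\Omega$ from the piecewise constant function by \eqref{Einstein} and \eqref{Omega}. Beyond each wall add a cell carrying the reflection $(E,-J)$ of the adjacent value. Let $a_{j\pm1/2}$ be the values of $a$ at the interfaces, and let $(a\Omega)_j$ and $(a\beta)_j$ be cell averages. With $F_j=F(U_j)$ and
$$
F_{j+1/2}:=\tfrac12(F_j+F_{j+1})-(U_{j+1}-U_j),
$$
the values at the next time level are
\be\label{scheme}
U_j':=U_j-\tfrac18\big(a_{j+1/2}F_{j+1/2}-a_{j-1/2}F_{j-1/2}\big)+\tau\,\big(0,\rho_j(a\Omega)_j\big).
\ee
The energy flux vanishes at both walls. Let $\overline U_{j+1/2}$ be the mean value associated above with $(U_j,U_{j+1})$, and put $Z_j:=-(a\beta)_jF_j+(0,\rho_j(a\Omega)_j)$. Then \eqref{scheme} is the convex combination
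\be\label{convex}
U_j'=\frac12(U_j+2\tau Z_j)+\frac{2-a_{j+1/2}-a_{j-1/2}}4\,U_j+\sum_\pm\frac{a_{j\pm1/2}}4\,\overline U_{j\pm1/2}.
\ee

{\sl Bounds.} In this proof, constants may depend on $x_0$, $R$, and the entropy considered. As long as $W\le2R+1$ and $A\ge1/2$, the functions $\beta$, $\Omega$, and $1/a$ are bounded. By \eqref{convex}, Lemma~\ref{source}, and the convexity of $W$, the density stays positive and
$$
\max_jW(U_j')\le(1+C\tau)\max_jW(U_j).
$$
Summing the first component of \eqref{scheme} shows that $m$ changes by at most $C\tau$ in one step. For small $\Delta$, both conditions therefore persist for a time depending only on $x_0$ and $R$.

{\sl Entropy inequalities.} Let $(\eta,\psi)$ be $X_b$ with $|b|>1$, or $-X_0$, and define
$$
\Psi_{j+1/2}:=a_{j+1/2}\Big(\tfrac12(\psi_j+\psi_{j+1})-(\eta_{j+1}-\eta_j)\Big).
$$
By Lemma~\ref{source} and \eqref{hessian}, we have $\eta(U_j+2\tau Z_j)=\eta_j+2\tau\nabla\eta_j\cdot Z_j+O(\tau^2)$. Combining \eqref{convex} and \eqref{jensen}, we obtain
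\be\label{discrete}
\aligned
\mathcal M_j&:=\frac{\eta(U_j')-\eta_j}\tau+\frac{\Psi_{j+1/2}-\Psi_{j-1/2}}\Delta\\
&\le\nabla\eta_j\cdot Z_j+(a\beta)_j\psi_j+C\tau-\frac1\Delta\sum_\pm a_{j\pm1/2}\,d_{j\pm1/2}.
\endaligned
\ee
By \eqref{gradient}, the first two terms on the right-hand side are the discrete form of $\Gamma_b$, or of $-\Gamma_0$. In particular they are bounded. The sum of $\tau\Delta\,\mathcal M_j$ over all cells and time steps telescopes and is bounded. It follows that
$$
\sum\tau\Delta\,|\mathcal M_j|\le C,\qquad \sum\tau\Delta\,d_{j+1/2}\le C\Delta .
$$
The entropy $\eta_2$ is continuous and strictly convex on the compact set $\{W\le2R+1\}$. The second bound thus implies that $U_{j+1}-U_j\to0$ in measure as $\Delta\to0$. By \eqref{scheme}, the same is true of $U_j'-U_j$.

{\sl Convergence.} Interpolate $\eta_j$ linearly in $t$, and $\Psi_{j+1/2}$ linearly in $x$. This gives a bounded vector field whose divergence equals $\mathcal M_j$ on each space-time cell. By Murat's lemma, this divergence is relatively compact in $H^{-1}_{\rm loc}$. The field differs from $(\eta,a\psi)$, evaluated on the piecewise constant approximation, by a term that tends to zero in $L^2$. Theorem~\ref{compactness} therefore applies.

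Along a subsequence, the approximations converge boundedly almost everywhere. By \eqref{Einstein}, so do the metric coefficients. Summation by parts in \eqref{scheme} and \eqref{discrete} then gives conditions (ii) and (iii) in the limit. For test functions that are not interior, we use that the numerical fluxes of $E$, $\eta_0$, and $\eta_b+\eta_{-b}$ vanish at the walls. Condition (i) follows from the bounds on $W$ and $A$.
\end{proof}

\begin{corollary}[Global existence with an inner wall]\label{wall}
If $x_0>0$ and $\|U_0\|\le\eps_0$, there is an entropy solution defined for all $t\ge0$.
\end{corollary}

\begin{proof}
Fix $T_*<\infty$. By Theorem~\ref{stability} and Lemma~\ref{rough}, every entropy solution with these data satisfies $A\ge3/4$ and $W\le R$ for $t\le T_*$, with $R$ depending only on $x_0$ and $T_*$. We apply Lemma~\ref{local} repeatedly. Each time, we restart from a Lebesgue point of $t\mapsto U(t)\in L^1(I)$ in the second half of the last time interval. At such a point the weak formulations on the two sides add up, so the concatenated function is an entropy solution. Until $T_*$ is reached, each step advances by a fixed amount. Since $T_*$ is arbitrary, the construction continues for all time.
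\end{proof}

\section{Reduction of the Young measure}\label{Young}

It remains to prove Theorem~\ref{compactness} and to remove the inner wall. We use the div-curl lemma (Murat, 1978; Tartar, 1979) in the manner of DiPerna (1983). A reduction theorem for measures on which $W$ is bounded is given by LeFloch and Yamazaki (2007). Our bound on $W$ is not uniform as $x_0\to0$, so we need a version that assumes only finite moments.

\begin{theorem}[Young measure reduction]\label{reduction}
Let $\nu$ be a probability measure on $\Ccal$ such that $\la\nu,(E\cosh^\lam u)^n\ra<\infty$ for all $\lam<\sigma$ and $n<\infty$. If
\be\label{Tartar}
\la\nu,X_b\wedge X_{b'}\ra=\la\nu,X_b\ra\wedge\la\nu,X_{b'}\ra,\qquad |b|,|b'|>1,
\ee
then $\nu$ is a Dirac mass.
\end{theorem}

\begin{proof}
{\sl Step 1. Commutation of the kernels.} For $\alpha_1,\alpha_2>0$, the function $e^{\alpha_1y+\alpha_2z}$ is a positive power of $\rho e^{k'u}$ for some $|k'|<k$. It is therefore $\nu$-integrable. We have
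$$
\sqrt\rho\,e^{\pm u}=e^{(2\pm\sqrt3)y+(2\mp\sqrt3)z},\qquad 2-\sqrt3>1/4 .
$$
Hence the upper bounds in \eqref{domination}, and in \eqref{laplace} for $\zeta\ge4$, belong to $L^2(\nu)$.

Set $\overline\chi(\xi):=\la\nu,\chi(\xi)\ra$. The values $\zeta\ge4$ correspond to $b>1$. By \eqref{laplace}, \eqref{Tartar}, and Fubini's theorem, the two sides of
\be\label{Tartar2}
\la\nu,\chi(\xi)\wedge\chi(\xi')\ra=\overline\chi(\xi)\wedge\overline\chi(\xi')
\ee
have the same absolutely convergent Laplace transform for $\zeta,\zeta'\ge4$. They thus agree almost everywhere. By dominated convergence both sides are continuous from the right in $(\xi,\xi')$, so \eqref{Tartar2} holds for all $\xi,\xi'$.

By \eqref{domination}, the function
$$
P_\xi(\xi'):=\la\nu,\chi(\xi)\wedge\Theta(\xi')\ra
$$
is entire in $\xi'$. Since $\chi(\xi)$ vanishes unless $y>\xi$, the relation \eqref{Tartar2} gives
\be\label{analytic}
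P_\xi(\xi')=\overline\chi(\xi)\wedge\overline\chi(\xi'),\qquad \xi'\le\xi .
\ee

{\sl Step 2. Intervals without mass.} Let $O\subset\RR$ be an open interval. Suppose that, for each $\xi\in O$, the function $\xi'\mapsto\overline\chi(\xi)\wedge\overline\chi(\xi')$ is real analytic on $O$. We claim that $\nu(y\in O)=0$.

Indeed, \eqref{analytic} then holds for all $\xi,\xi'\in O$. Subtracting \eqref{Tartar2}, we obtain for $\xi<\xi'$ in $O$
$$
\big\la\nu,\one_{\xi<y\le\xi'}\,\Theta(\xi)\wedge\Theta(\xi')\big\ra=0 .
$$
If $\xi'-\xi\le1$, the expansion \eqref{expansion} turns this into
$$
\big\la\nu,\one_{\xi<y\le\xi'}\,\rho\big\ra\le C(\xi'-\xi)\,\big\la\nu,\one_{\xi<y\le\xi'}\,\rho\,e^{4\sqrt{|z|}}\big\ra .
$$
The function $\rho e^{4\sqrt{|z|}}\le Ce^{4y+4z+|z|}$ is $\nu$-integrable. We sum the inequality over a partition of a compact subinterval of $O$ and let the mesh tend to zero. Since $\rho>0$ where $y$ is finite, the claim follows.

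{\sl Step 3. The invariant $y$ takes at most one finite value.} Let $\xi_*$ be such that $\nu(y>\xi_*)>0$. If the vectors $\overline\chi(\xi)$, $\xi>\xi_*$, were all collinear, Step~2 would apply to $O=(\xi_*,\infty)$ and give a contradiction. There are thus $\xi_*<\xi_1<\xi_2$ such that $\overline\chi(\xi_1)$ and $\overline\chi(\xi_2)$ are linearly independent.

By \eqref{analytic}, the wedge products of $\overline\chi(\xi')$ with these two vectors are analytic for $\xi'<\xi_1$. Hence $\overline\chi$ itself is analytic on $(-\infty,\xi_1)$, and Step~2 gives $\nu(-\infty<y\le\xi_*)=0$. This holds for every $\xi_*$ with $\nu(y>\xi_*)>0$. Therefore $y$ is constant $\nu$-almost everywhere on $\{\rho>0\}$.

{\sl Step 4. Conclusion.} The hypotheses are invariant under $u\mapsto-u$, so the same holds for $z$. Thus $\nu$ has some mass $\alpha$ at a single state with $\rho>0$, and mass $1-\alpha$ at the vacuum. By \eqref{wedge}, $X_b\wedge X_{b'}$ does not vanish at that state when $b\ne b'$. The relation \eqref{Tartar} gives $\alpha=\alpha^2$.
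\end{proof}

\begin{proof}[Proof of Theorem~\ref{compactness}]
The coefficients $a_l$ might oscillate in time. We therefore consider the Young measure $\varpi=\varpi_{t,x}$ generated by a subsequence of the pairs $(U_l,a_l)$.

For $0<\lam<\sigma$, the sets $\{E\cosh^\lam u\le R\}$ are compact subsets of $\Ccal$. By \eqref{size}, each $X_b$ is continuous on these sets once $\lam$ is close enough to $\sigma$, and is bounded by a constant times a power of $E\cosh^\lam u$. For $|b|<1$ this follows instead from $\eta_b\le CE^q$. The first hypothesis thus implies that $\varpi$ is carried by $\Ccal\times[a_*,1]$ and has finite moments of all orders in $E\cosh^\lam u$. It also implies that $\varpi$ represents the weak limits of the products considered below.

The vector field $(0,a_l)$ has divergence $\del_xa_l$, which is relatively compact in $H^{-1}_{\rm loc}$. We apply the div-curl lemma to this field and $(\eta_b,a_l\psi_b)$, and then to two fields of the latter type. For $|b|,|b'|>1$ and almost everywhere, we get
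$$
\la\varpi,a\eta_b\ra=\la\varpi,a\ra\la\varpi,\eta_b\ra,
$$
$$
\la\varpi,a\,X_b\wedge X_{b'}\ra=\la\varpi,\eta_b\ra\la\varpi,a\psi_{b'}\ra-\la\varpi,a\psi_b\ra\la\varpi,\eta_{b'}\ra .
$$
By continuity in $b,b'$, the exceptional set can be chosen independently of these parameters. Define a probability measure $\nu$ on $\Ccal$ by
$$
\la\nu,\phi\ra:=\la\varpi,a\,\phi(U)\ra/\la\varpi,a\ra .
$$
The two identities show that $\nu$ satisfies \eqref{Tartar}. By Theorem~\ref{reduction}, it is a Dirac mass. Since $a\ge a_*$, the marginal of $\varpi$ in $U$ is the same Dirac mass, and $U_l$ converges locally in measure. The remaining assertions follow from the continuity and integrability properties noted above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
Take a sequence $x_0=x_l\to0$. Restricting the data to $(x_l,\pi/2)$ does not increase \eqref{norm}, so Corollary~\ref{wall} provides global solutions $U_l$. We extend them by zero for $x<x_l$. They satisfy \eqref{main1} and \eqref{main2} uniformly in $l$, and $1/2\le a_l\le1$.

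On each set $(0,T)\times(x_*,\pi/2)$ with $x_*>0$, the functions $X_b(U_l)$, $\Gamma_b$, and $\del_xa_l$ are then bounded in every $L^n$. For $|b|>1$, condition (iii) states that
$$
\Gamma_b-\del_t\eta_b(U_l)-\del_x\big(a_l\psi_b(U_l)\big)
$$
is a non-negative measure. Testing with a fixed cut-off shows that its mass is locally bounded, uniformly in $l$. By Murat's lemma, Theorem~\ref{compactness} applies. After a diagonal extraction, $U_l\to U$ almost everywhere on $(0,\infty)\times(0,\pi/2)$.

By \eqref{main2}, the convergence holds in $L^n((0,T)\times(0,\pi/2))$ for all finite $n$ and $T$. In particular, no mass is lost at the center. Along a further subsequence, $m_l$ and $\delta_l$ converge almost everywhere to the functions defined from $U$ by \eqref{Einstein} with $x_0=0$. All the terms in conditions (ii) and (iii) converge in $L^1$ on the support of any test function, up to the boundary $x=\pi/2$. Condition (i) follows from \eqref{main1}, \eqref{main2}, and Fatou's lemma. Hence $U$ is a global entropy solution with data $U_0$.
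\end{proof}

\section*{References}

{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{1pt}}

\item P. Bizo\'n and A. Rostworowski (2011), Weakly turbulent instability of anti-de Sitter spacetime, {\sl Phys. Rev. Lett.} 107, 031102.

\item J.-M. Bony (1987), Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, {\sl Journ\'ees \'Equations aux D\'eriv\'ees Partielles}, Saint-Jean-de-Monts.

\item A.Y. Burtscher and P.G. LeFloch (2014), The formation of trapped surfaces in spherically-symmetric Einstein--Euler spacetimes with bounded variation, {\sl J. Math. Pures Appl.} 102, 1164--1217.

\item G.-Q. Chen and M. Perepelitsa (2015), Vanishing viscosity solutions of the compressible Euler equations with spherical symmetry and large initial data, {\sl Comm. Math. Phys.} 338, 771--800.

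\item M. Dafermos and G. Holzegel (2006), Dynamic instability of solitons in $4+1$ dimensional gravity with negative cosmological constant, unpublished manuscript.

\item R.J. DiPerna (1983), Convergence of approximate solutions to conservation laws, {\sl Arch. Rational Mech. Anal.} 82, 27--70.

\item J. Glimm (1965), Solutions in the large for nonlinear hyperbolic systems of equations, {\sl Comm. Pure Appl. Math.} 18, 697--715.

\item J. Groah and B. Temple (2004), Shock-wave solutions of the Einstein equations with perfect fluid sources: existence and consistency by a locally inertial Glimm scheme, {\sl Mem. Amer. Math. Soc.} 172, no.~813.

\item S.W. Hawking and D.N. Page (1983), Thermodynamics of black holes in anti-de Sitter space, {\sl Comm. Math. Phys.} 87, 577--588.

\item G. Holzegel, J. Luk, J. Smulevici, and C. Warnick (2020), Asymptotic properties of linear field equations in anti-de Sitter space, {\sl Comm. Math. Phys.} 374, 1125--1178.

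\item G. Holzegel and J. Smulevici (2013), Stability of Schwarzschild--AdS for the spherically symmetric Einstein--Klein--Gordon system, {\sl Comm. Math. Phys.} 317, 205--251.

\item F. Huang and Z. Wang (2003), Convergence of viscosity solutions for isothermal gas dynamics, {\sl SIAM J. Math. Anal.} 34, 595--610.

\item C. Kehle and G. Moschidis (2026), Weakly turbulent dynamics on Schwarzschild--AdS black hole spacetimes, arXiv:2604.12118.

\item M. Kunik, H. Liu, and G. Warnecke (2020), Radially symmetric solutions of the ultra-relativistic Euler equations, arXiv:2002.01181.

\item P.D. Lax (1971), Shock waves and entropy, in {\sl Contributions to Nonlinear Functional Analysis}, Academic Press, 603--634.

\item B. Le Floch and P.G. LeFloch (2026a), Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection, arXiv:2605.31585.

\item B. Le Floch and P.G. LeFloch (2026b), An infinite family of conservation laws for perfect compressible fluids, arXiv:2610.40836.

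\item P.G. LeFloch and V. Shelukhin (2005), Symmetries and global solvability of the isothermal gas dynamics equations, {\sl Arch. Rational Mech. Anal.} 175, 389--430.

\item P.G. LeFloch and M. Yamazaki (2007), Entropy solutions of the Euler equations for isothermal relativistic fluids, {\sl Int. J. Dyn. Syst. Differ. Equ.} 1, 20--37; arXiv:math/0701042.

\item G. Moschidis (2020), A proof of the instability of AdS for the Einstein--null dust system with an inner mirror, {\sl Anal. PDE} 13, 1671--1754.

\item G. Moschidis (2023), A proof of the instability of AdS for the Einstein--massless Vlasov system, {\sl Invent. Math.} 231, 467--672.

\item F. Murat (1978), Compacit\'e par compensation, {\sl Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 5, 489--507.

\item F. Murat (1981), L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$, {\sl J. Math. Pures Appl.} 60, 309--322.

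\item D.N. Page and K.C. Phillips (1985), Self-gravitating radiation in anti-de Sitter space, {\sl Gen. Relativity Gravitation} 17, 1029--1042.

\item B. Perthame and A.E. Tzavaras (2000), Kinetic formulation for systems of two conservation laws and elastodynamics, {\sl Arch. Rational Mech. Anal.} 155, 1--48.

\item D. Serre (1986), La compacit\'e par compensation pour les syst\`emes hyperboliques non lin\'eaires de deux \'equations \`a une dimension d'espace, {\sl J. Math. Pures Appl.} 65, 423--468.

\item F. Shao, D. Wei, and Z. Zhang (2024), Self-similar imploding solutions of the relativistic Euler equations, preprint.

\item J. Smoller and B. Temple (1993), Global solutions of the relativistic Euler equations, {\sl Comm. Math. Phys.} 156, 67--99.

\item L. Tartar (1979), Compensated compactness and applications to partial differential equations, in {\sl Nonlinear Analysis and Mechanics: Heriot--Watt Symposium}, Vol.~IV, Pitman, 136--212.

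\item N. Tsuge (2006), Global $L^\infty$ solutions of the compressible Euler equations with spherical symmetry, {\sl J. Math. Kyoto Univ.} 46, 457--524.

\end{list}
}

\end{document}
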